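\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{theoremE}{Theorem E}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
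\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Pseudoeffective cycles, reduction modulo $p$, and positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth projective fivefold over $\QQ$ with a two-dimensional cycle that is not pseudoeffective, although its class is effective modulo every large prime. The same happens on a projective bundle over a Grassmannian, where the numerical groups do not depend on the characteristic. We also show that interior classes of the nef cone always stay nef modulo large primes only in the cases of curves and divisors. Our cycles are cohomologous to closed strongly positive currents, so the positive form of the Hodge conjecture fails already for cohomology classes. Finally, we disprove Demailly's approximation statement for currents of bidimension $(1,1)$.
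\end{abstract}

\maketitle

\section{Introduction}

This article compares the positivity of an algebraic cycle in characteristic zero with the positivity of its reductions. Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field. A $k$-dimensional cycle on $X$ is \emph{pseudoeffective} if its numerical class is a limit of classes of effective cycles with rational coefficients. Dually, given an ample divisor $h$ and a cycle $\eta$ of codimension $k$, set
\[
\eps_h(\eta)=\inf_V \frac{\eta\cdot V}{h^k\cdot V},
\]
where $V$ runs over the $k$-dimensional subvarieties of $X$. The cycle $\eta$ is \emph{nef} if $\eps_h(\eta)\geq 0$, and it lies in the interior of the nef cone if $\eps_h(\eta)>0$. The general theory of these cones is developed in \cite{FL}.

If $X$ is defined over $\QQ$, then $X$ and its cycles can be reduced modulo all large primes. Effective cycles have effective reductions, so the pseudoeffective cone can only grow. One would like to know whether this growth becomes negligible as $p\to\infty$.

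\begin{question}\label{Q:modp}
Let $X$ be a smooth projective variety over $\QQ$.
\begin{enumerate}
\item If a cycle $\eta$ of codimension $k$ lies in the interior of the nef cone in characteristic zero, is $\eta_p$ nef for $p\gg0$?
\item If $\zeta$ is a $k$-dimensional cycle and $\zeta_p$ is pseudoeffective for all $p\gg 0$, is $\zeta$ pseudoeffective in characteristic zero?
\end{enumerate}
\end{question}

Both answers are positive for $k=1$, because ampleness is an open condition. They are also positive for $k=n-1$, by the duality theorem of Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP}; see Remark \ref{R:known}. Nefness of divisors can be lost under specialization, as shown by Langer \cite{Lan} in mixed characteristic and by Lesieutre \cite{Les} for real divisors in complex families. In those examples the classes lie on the boundary of the nef cone. In higher codimension, Debarre, Ein, Lazarsfeld and Voisin \cite{DELV} found nef classes on abelian varieties that are not pseudoeffective. So one cannot hope to answer Question \ref{Q:modp} by spreading out effective representatives of nef classes.

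Our first result answers part (1) for all $n$ and $k$.

\begin{theoremA}[cf.\ Theorem \ref{T:threshold} and Corollary \ref{C:nef}]
Let $E$ be an elliptic curve over $\QQ$ without complex multiplication, and let $h$ be the product polarization of $E^4$. There is an explicit cycle $\eta$ of codimension two on $E^4$ such that
\[
\eps_h(\eta)=1, \quad\text{while}\quad \eps_h(\eta_p)=-1 \ \text{ for every prime $p$ of good reduction}.
\]
Consequently, Question \ref{Q:modp}(1) has a negative answer whenever $2\leq k\leq n-2$.
\end{theoremA}

The surfaces responsible for this jump have classes that do not come from algebraic cycles in characteristic zero. To address part (2), we embed $E^4$ in a larger variety in such a way that the new part of these classes dies, while the obstruction to pseudoeffectivity survives. This gives our main result.

\begin{theoremB}[cf.\ Theorem \ref{T:main} and Corollary \ref{C:psef}]
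Let $2\leq k\leq n-3$. There are a smooth projective $n$-fold over $\QQ$ and a $k$-dimensional cycle $\zeta$ on it such that $\zeta$ is not pseudoeffective over $\CC$, but $\zeta_p$ is homologous to an effective cycle with rational coefficients for every $p\gg0$.

There is also such an example, with $k=2$, on a projective bundle over a Grassmannian.
\end{theoremB}

In the last example, the cones of surfaces in all characteristics lie in a single vector space of dimension four, and they do not converge to the complex cone. The same mechanism works over $\CC$, with complex multiplication in place of reduction modulo $p$.

\begin{theoremC}[cf.\ Corollary \ref{C:family}]
There are a smooth projective family of fivefolds over a complex curve, and a family of two-dimensional cycles $\zeta_t$, such that the set of $t$ for which $\zeta_t$ is pseudoeffective is countable and dense in the classical topology.
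\end{theoremC}

We next turn to the analytic description of pseudoeffectivity. An effective cycle on a complex variety defines a closed strongly positive current, and Harvey and Knapp \cite{HK} raised the problem of a converse. Lawson \cite{Law} showed that a rational class containing such a current need not have an effective multiple, so one has to allow limits. Demailly \cite{Dem} considered the following statement, which he showed to imply the Hodge conjecture, and which he proved for divisors.
\begin{quote}
$(\mathrm{HC}^+)$ \ A closed strongly positive current of bidimension $(k,k)$ whose class lies in the real span of the Hodge classes is a weak limit of effective cycles with real coefficients.
\end{quote}
Babaee and Huh \cite{BH} disproved $(\mathrm{HC}^+)$ on a toric fourfold, and Adiprasito and Babaee \cite{AB} did so for all $2\leq k\leq n-2$. These counterexamples concern the currents themselves. They leave open the weaker statement about classes, which is true for $k=1$ and for $k=n-1$.

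\begin{question}\label{Q:currents}
If an algebraic cycle is cohomologous to a closed strongly positive current, is it pseudoeffective?
\end{question}

\begin{theoremD}[cf.\ Corollary \ref{C:currents}]
Question \ref{Q:currents} has a negative answer whenever $2\leq k\leq n-3$, even for currents that dominate a power of a K\"ahler form.
\end{theoremD}

A simpler version of the construction treats $(\mathrm{HC}^+)$ for $k=1$, the case that the results above do not cover.

\begin{theoremE}[cf.\ Theorem \ref{T:curves}]
The statement $(\mathrm{HC}^+)$ fails in bidimension $(1,1)$ on the blow-up of $\PP^3$ along a smooth curve.
\end{theoremE}

Our method does not settle Question \ref{Q:modp}(2) or Question \ref{Q:currents} in the remaining case $k=n-2$.

As in \cite{DELV}, our nef classes come from the positivity of $\int_S a\wedge\overline a$ for a holomorphic two-form $a$. We then correct $a\wedge\overline a$ by a transcendental class. In terms of linear algebra, this is Thorpe's device of adding a four-form to a curvature operator \cite{Tho}.

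\subsection*{Notation}
Cycles have rational coefficients unless stated otherwise. We say that a cycle \emph{has effective class} if it is homologous to an effective cycle. Cohomology has coefficients in $\CC$ for complex varieties. It has coefficients in $\overline{\QQ}_\ell$, with $\ell\neq p$ and Tate twists trivialized, for varieties over $\overline{\FF}_p$. We often use the same symbol for a cycle and its cohomology class. For objects over $\QQ$, we fix models over some $\ZZ[1/N]$, and the subscript $p$ denotes base change to $\overline{\FF}_p$.

\section{Basics of the fourth power of an elliptic curve}\label{S:basics}

\begin{convention}
In this section, $E$ is an elliptic curve over $\CC$ or over $\overline{\FF}_p$, with origin $o$. We set $A=E^4$, with projections $\pi_1,\dots,\pi_4$, and we write $u_i=\pi_i^*u$ for $u\in H^1(E)$. The ring $H^*(A)$ is the exterior algebra on $H^1(E)^{\oplus4}$. A class is \emph{invariant} if it is fixed by the diagonal action of $\SL(H^1(E))$. A basis $x,y$ of $H^1(E)$ is \emph{normalized} if $xy$ is the class of $o$.
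\end{convention}

Consider the divisors $f_i=\pi_i^*o$ and, for $i\neq j$, $d_{ij}=(\pi_i+\pi_j)^*o-f_i-f_j$. Pullback on $H^1$ is additive in the homomorphism, so in every normalized basis
\[
f_i=x_iy_i \quad\text{and}\quad d_{ij}=x_iy_j+x_jy_i .
\]
In particular, these classes are invariant, $f_i^2=0$, and $d_{ij}^2=-2f_if_j$.

\begin{definition}\label{D:classes}
Set
\[
h=f_1+f_2+f_3+f_4,\quad D_1=f_1+f_2-f_3-f_4,\quad D_2=d_{13}+d_{24},\quad D_3=d_{14}-d_{23},
\]
and
\[
\gamma=2h^2+D_1^2+D_2^2+D_3^2 .
\]
Let $\cT\subseteq H^4(A)$ be the span of the classes $u_1u_2u_3u_4$ with $u\in H^1(E)$. We write $\equiv$ for congruence modulo $\cT$.
\end{definition}

Each divisor $h\pm D_j$ is nef. Indeed, in cohomology, $h\pm D_1$ is $2(f_1+f_2)$ or $2(f_3+f_4)$, and
\begin{equation}\label{e:nefdivisors}
h\pm D_2=(\pi_1\pm\pi_3)^*o+(\pi_2\pm\pi_4)^*o,\qquad
h\pm D_3=(\pi_1\pm\pi_4)^*o+(\pi_2\mp\pi_3)^*o .
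\end{equation}

\begin{lemma}\label{L:invariant}
If $\beta\in H^*(A)$ is an invariant class of positive degree, then $\beta\cdot\cT=0$.
\end{lemma}

\begin{proof}
Complete a given nonzero $x\in H^1(E)$ to a normalized basis. The class $\beta$ is fixed by the substitutions $(x,y)\mapsto(sx,s^{-1}y)$, so each of its monomials has as many factors $x_i$ as factors $y_j$. Each monomial therefore contains some $x_i$, and $\beta\cdot x_1x_2x_3x_4=0$.
\end{proof}

\begin{lemma}\label{L:identities}
Given a normalized basis $x,y$, set
\[
a=2(x_1x_2+x_3x_4),\qquad b=x_1y_2-x_2y_1+x_3y_4-x_4y_3,\qquad c=2(y_1y_2+y_3y_4).
\]
Then the following hold.
\begin{enumerate}
\item $\gamma=b^2-ac$.
\item $\gamma\equiv3b^2\equiv-\frac32ac$.
\item $h^4=24$, $\gamma\cdot h^2=24$, and $\gamma^2=120$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P=f_1f_2+f_3f_4$ and $Q=(f_1+f_2)(f_3+f_4)$. Then
\[
h^2=2P+2Q,\qquad D_1^2=2P-2Q,\qquad D_2^2+D_3^2=-2Q+2d_{13}d_{24}-2d_{14}d_{23},
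\]
so that $\gamma=6P+2d_{13}d_{24}-2d_{14}d_{23}$. Abbreviating $u_1v_2w_3z_4$ to $[uvwz]$, we have
\begin{align*}
d_{13}d_{24}&=-[xxyy]-[yyxx]+[xyyx]+[yxxy],\\
d_{14}d_{23}&=[xxyy]+[yyxx]-[xyxy]-[yxyx],\\
b^2&=2P+2\bigl([xyxy]+[xyyx]+[yxxy]+[yxyx]\bigr),\\
ac&=-4P+4\bigl([xxyy]+[yyxx]\bigr),
\end{align*}
and (1) follows.

For $u=sx+ty$ we have $s^2a+2stb+t^2c=2(u_1u_2+u_3u_4)$, whose square is $8u_1u_2u_3u_4\in\cT$. Taking the coefficient of $s^2t^2$ gives $2b^2+ac\in\cT$. Together with (1), this proves (2).

For (3), note that $(\sum M_{ij}x_iy_j)^4=24\det M$ for every $4\times4$ matrix $M$. Hence $(h+tb)^4=24(1+t^2)^2$, and so $h^4=b^4=24$ and $h^2b^2=8$. By Lemma \ref{L:invariant}, both $h^2$ and $\gamma$ annihilate $\cT$. It follows that $\gamma\cdot h^2=3b^2h^2=24$, and that
\[
0=\gamma\cdot(2b^2+ac)=2b^4-b^2ac-a^2c^2 .
\]
As $a^2c^2=64\,x_1x_2x_3x_4y_1y_2y_3y_4=64$, we obtain $b^2ac=-16$. Therefore $\gamma^2=24+32+64=120$.
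\end{proof}

The next two lemmas show that the sign of $\gamma$ on surfaces depends on $\End(E)$.

\begin{lemma}\label{L:nonCM}
If $E$ is a complex elliptic curve with $\End(E)=\ZZ$, then $\gamma$ is nef.
\end{lemma}

\begin{proof}
Let $S\subseteq A$ be a surface. We first show that $S\cdot\cT=0$. The function $q(u)=\int_Su_1u_2u_3u_4$ is a quartic form on $H^1(E,\CC)$ that is defined over $\QQ$. Write $E=\CC/(\ZZ+\tau\ZZ)$, and let $e,e'$ be the basis of $H^1(E,\QQ)$ dual to $1,\tau$. Then $\omega=e+\tau e'$ spans $H^{1,0}(E)$. Only forms of type $(2,2)$ have a nonzero integral over $S$, so $q(s\omega+t\overline\omega)$ is a constant multiple of $s^2t^2$. Thus $q(e+ze')\in\QQ[z]$ is a constant multiple of $(z-\tau)^2(z-\overline\tau)^2$. If $q\neq0$, then $\tau$ is quadratic over $\QQ$, and $E$ has complex multiplication. Hence $q=0$.

Now rescale $\omega$ so that $\int_Ei\,\omega\wedge\overline\omega=1$, and use the normalized basis $x=\omega$, $y=i\overline\omega$. Then $a$ is a holomorphic two-form and $c=-\overline a$. By Lemma \ref{L:identities}(2),
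\[
\gamma\cdot S=-\tfrac32\int_Sac=\tfrac32\int_Sa\wedge\overline a\geq0. \qedhere
\]
\end{proof}

\begin{lemma}\label{L:CM}
Suppose that $\End(E)\neq\ZZ$. For every rational $0\leq\lambda<\frac13$, there is an effective two-dimensional cycle $Z_\lambda$ on $A$ with $Z_\lambda\equiv h^2-\lambda\gamma$.
\end{lemma}

\begin{proof}
Choose an endomorphism that is not an integer, and subtract its dual. The result is a nonzero endomorphism $\phi$ of trace zero. If $m=\deg\phi$, then $\phi$ acts on $H^1(E)$ with eigenvalues $\pm\alpha$, where $\alpha^2=-m$. Take a normalized basis with $\phi^*x=\alpha x$ and $\phi^*y=-\alpha y$. For integers $r$ and $s$,
\[
(r\pi_1+s\phi\pi_2)^*o=(rx_1+s\alpha x_2)(ry_1-s\alpha y_2)=r^2f_1+s^2mf_2-rs\alpha(x_1y_2-x_2y_1),
\]
and similarly for the indices $3,4$. Therefore, for $t=s/r$,
\[
h-t\alpha b=r^{-2}\bigl((r\pi_1+s\phi\pi_2)^*o+(r\pi_3+s\phi\pi_4)^*o\bigr)+(1-t^2m)(f_2+f_4).
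\]
When $t^2m<1$, this is the class of an ample $\QQ$-divisor. Indeed, it is the pullback of an ample class under the isogeny $(r\pi_1+s\phi\pi_2,\ \pi_2,\ r\pi_3+s\phi\pi_4,\ \pi_4)$. The same holds with $-t$ in place of $t$, and the square of an ample class is represented by an effective cycle. So
\[
\tfrac12\bigl((h-t\alpha b)^2+(h+t\alpha b)^2\bigr)=h^2-t^2m\,b^2\equiv h^2-\tfrac{t^2m}{3}\,\gamma,
\]
where the left-hand side is the class of an effective cycle. Choose a nonzero rational $t$ with $3\lambda\leq t^2m<1$. A convex combination of this cycle with an effective representative of $h^2$ is the desired $Z_\lambda$.
\end{proof}

\begin{remark}\label{R:Deuring}
Every elliptic curve over $\overline{\FF}_p$ satisfies $\End(E)\neq\ZZ$ \cite[Theorem V.3.1]{Sil}. Lemma \ref{L:CM} therefore applies at ordinary and supersingular primes alike.
\end{remark}

\section{Cones of surfaces modulo $p$: A discussion}\label{S:discussion}

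We now state the two theorems from which Theorems A--D are derived. They are proved in Section \ref{S:details}. We keep the notation of Definition \ref{D:classes}, and we note that $h$, the $D_j$, and $\gamma$ are defined over any field of definition of $E$.

\begin{theorem}\label{T:threshold}
Let $E$ be an elliptic curve over $\CC$ or over $\overline{\FF}_p$. Then $\eps_h(\gamma)=0$ if $\End(E)=\ZZ$, and $\eps_h(\gamma)=-1$ otherwise.
\end{theorem}

The class of the cycle $Z_\lambda$ depends on $\phi$, but only through its component in $\cT$. The embeddings described next erase this component. They also make every surface outside $A$ useless for approximating a cycle supported on $A$.

\begin{definition}\label{D:isolating}
Let $E$ be a complex elliptic curve. A closed embedding $\iota\colon A\to W$ of $A=E^4$ in a smooth projective variety is \emph{isolating} if it has the following properties.
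\begin{enumerate}
\item[(I1)] There is a cycle $\widetilde\gamma$ of codimension two on $W$ with $\iota^*\widetilde\gamma=\gamma$ in $H^4(A)$.
\item[(I2)] We have $\iota^*H^4(W)\cdot\cT=0$. Equivalently, by Poincar\'e duality, $\iota_*\cT=0$.
\item[(I3)] There are divisors $L$ and $\Lambda$ on $W$ such that $\iota^*L=0$ in $H^2(A)$, $\Lambda$ is ample, and $|L-\Lambda|$ has no base points outside $A$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:main}
Let $\iota\colon A\to W$ be an isolating embedding, and set $\zeta=\iota_*(4h^2-\gamma)$.
\begin{enumerate}
\item If $\End(E)=\ZZ$, then there is a nef cycle $\Gamma$ on $W$ with $\Gamma\cdot\zeta=-24$. In particular, $\zeta$ is not pseudoeffective.
\item If $\End(E)\neq\ZZ$, then $\zeta$ has effective class.
\item If $E$, $W$ and $\iota$ are defined over $\QQ$, then $\zeta_p$ has effective class for all $p\gg0$.
\item In all cases, $\zeta$ is cohomologous to a closed strongly positive current.
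\end{enumerate}
\end{theorem}

\begin{remark}[Curves and divisors]\label{R:known}
For comparison, we recall why Question \ref{Q:modp} has a positive answer when $k=1$ or $k=n-1$. If $k=1$, an interior nef class is ample by Kleiman's criterion, and it remains ample modulo $p\gg0$.

Let $k=n-1$. By \cite{BDPP}, the dual of the pseudoeffective cone of divisors is the closure of the cone spanned by the curves $\mu_*(H_1\cdots H_{n-1})$, with $\mu$ birational and the $H_i$ very ample. An interior class is thus a finite positive combination of such curves. This identity holds in cohomology, since numerical and homological equivalence agree for complex one-cycles. It therefore spreads out, and curves of this form are nef in every characteristic.

In both cases, part (2) follows from part (1), because a cycle that is not pseudoeffective is negative against some interior nef class.
\end{remark}

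\section{Cones of surfaces modulo $p$: Examples}\label{S:examples}

We give two constructions of isolating embeddings. In the first, $A$ is a divisor. In the second, all the cohomology of $W$ is algebraic.

\begin{example}[A fivefold]\label{E:fivefold}
Let $E_t$ be the Legendre curve $v^2=u(u-1)(u-t)$. Let $Y\to\PP^1$ be a smooth projective model over $\QQ$ of the fourth fiber power of this family, so that the fiber over $t\neq0,1,\infty$ is $A_t=E_t^4$. The curve $E_3$ has $j$-invariant $21952/9$, which is not an integer, so it has no complex multiplication. Fix a smooth very ample divisor $H\subseteq Y$ that is defined over $\QQ$ and transversal to $A_3$. Let $U\subseteq\PP^1\setminus\{0,1,\infty\}$ be the open set of those $t$ for which $H$ is transversal to $A_t$.

Fix $t\in U(\CC)$, and write $A=A_t$ and $C=A\cap H$. Let $W=W_t$ be the blow-up of $Y$ along the smooth threefold $C$, with exceptional divisor $G$. Since $C$ is a divisor on $A$, the strict transform of $A$ is isomorphic to $A$. It meets $G$ transversally along $C$. We claim that the resulting embedding $\iota\colon A\to W$ is isolating.

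The divisors $f_i$ and $d_{ij}$ are defined on the whole family, and they extend to $Y$ by taking closures. This gives (I1).

For (I2), recall that the monodromy of the Legendre family on $H^1(E_t)$ has finite index in $\SL_2(\ZZ)$, and so is Zariski dense in $\SL_2$. Every class on $A$ that is restricted from $Y$ is therefore invariant. By the blow-up formula, $H^4(W)$ is spanned by the pullback of $H^4(Y)$ and by the classes obtained from $H^2(C)$ by pulling back to $G$ and pushing forward. Classes of the first kind restrict to invariant classes on $A$, and these annihilate $\cT$ by Lemma \ref{L:invariant}. A class of the second kind restricts to the Gysin image in $H^4(A)$ of a class in $H^2(C)$. By the Lefschetz hyperplane theorem, that class is the restriction of some $\beta\in H^2(A)$, so its Gysin image is $\beta\cdot H|_A$. As $H|_A$ is invariant, this also annihilates $\cT$.

For (I3), let $F$ be the class of a fiber of $Y\to\PP^1$, and use $H$ and $F$ also for their pullbacks to $W$. The ideal of $C$ in $Y$ is a quotient of $\cO(-H)\oplus\cO(-F)$, so $L_0=H+F-G$ is base point free. It is also ample over $Y$, and hence $\Lambda=L_0+H$ is ample. Set $L=2L_0$. We have $F|_A\sim0$ and $G|_A\sim H|_A$, so $\iota^*L=0$. Finally, $L-\Lambda=F-G$ is linearly equivalent to the divisor $\iota(A)$.
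\end{example}

\begin{example}[A projective bundle over a Grassmannian]\label{E:bundle}
Let $E$ be an elliptic curve over $\QQ$. The divisors $2h\pm D_j$ are ample, so their triples are very ample. Thus the vector bundle
\[
\mathcal Q=\bigoplus_{j=1}^3\Bigl(\cO_A\bigl(3(2h+D_j)\bigr)\oplus\cO_A\bigl(3(2h-D_j)\bigr)\Bigr)
\]
defines an embedding of $A$ in a Grassmannian $P$. The image of $H^4(P)$ in $H^4(A)$ is spanned by
\begin{equation}\label{e:chern}
c_1(\mathcal Q)^2=36^2h^2\quad\text{and}\quad\ch_2(\mathcal Q)=90h^2+9\gamma .
\end{equation}

Let $q=\dim P$. For suitable $e\geq1$ and $r>3q$, the bundle $\mathcal V=\cO_P(e)^{\oplus r}$ has a section $s_0$ over $\QQ$ whose zero scheme is $A$. Put $M=r+q$, and choose general sections $s_1,\dots,s_M$ of $\mathcal V$ over $\QQ$. These have two properties.
\begin{itemize}
\item They generate $\mathcal V$. Indeed, failure at a given point is a condition of codimension $M-r+1>q$.
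\item If $(t_1,\dots,t_M)\neq0$, then $\sum_{i=0}^Mt_is_i$ vanishes at no more than one point. Indeed, vanishing at two given points is a condition of codimension $2r$, while $[t_0:\dots:t_M]$ and the two points depend on $M+2q<2r$ parameters.
\end{itemize}
Define
\[
W=\Bigl\{(z,[t])\in P\times\PP^M:\ \textstyle\sum_{i=0}^Mt_is_i(z)=0\Bigr\}.
\]
By the first property, $W$ is the projectivization of a vector bundle of rank $q+1$ on $P$. The fiber of the projection $\psi\colon W\to\PP^M$ over $[1:0:\dots:0]$ is $A$. By the second property, $\psi$ is finite over the complement of this point. We claim that the inclusion $\iota$ of this fiber is isolating.

The cohomology of $W$ is generated over that of $P$ by $c_1(\psi^*\cO(1))$, which vanishes on $A$. So (I1) and (I2) follow from \eqref{e:chern} and Lemma \ref{L:invariant}. For (I3), let $\Lambda$ be any ample divisor on $W$. Choose $m$ so that $\psi_*\cO_W(-\Lambda)\otimes\cO(m)$ is globally generated, and let $L$ be a divisor with $\cO_W(L)=\psi^*\cO(m)$. The map $\psi^*\psi_*\cO_W(L-\Lambda)\to\cO_W(L-\Lambda)$ is surjective over the locus where $\psi$ is finite. Hence $|L-\Lambda|$ has no base points outside $A$.

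Note that the space of numerical classes of two-dimensional cycles has dimension four, both for $W$ and for its reductions.
\end{example}

\section{Cones of surfaces modulo $p$: Details}\label{S:details}

\subsection{Extending a nef class}

\begin{lemma}\label{L:extend}
Let $\iota\colon A\to W$ be an isolating embedding. If $\gamma$ is nef, then there is a nef cycle $\Gamma$ on $W$ with $\iota^*\Gamma=\gamma$.
\end{lemma}

\begin{proof}
Represent $\widetilde\gamma$ by a smooth form and $\Lambda$ by a K\"ahler form. By compactness, there is an integer $N>0$ such that $\widetilde\gamma\cdot S\geq-N\,\Lambda^2\cdot S$ for every surface $S\subseteq W$. Set
\[
\Gamma=\widetilde\gamma+N\,L\cdot\Lambda .
\]
Then $\iota^*\Gamma=\gamma$, so $\Gamma$ is nonnegative on the surfaces contained in $A$. If $S\not\subseteq A$, then some member of $|L-\Lambda|$ does not contain $S$. Therefore $L\cdot\Lambda\cdot S\geq\Lambda^2\cdot S$, and again $\Gamma\cdot S\geq0$.
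\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:threshold}]
Suppose that $\End(E)=\ZZ$. Then $E$ is complex by Remark \ref{R:Deuring}, and $\eps_h(\gamma)\geq0$ by Lemma \ref{L:nonCM}. The form $a$ in the proof of that lemma vanishes on $E\times o\times E\times o$, so $\eps_h(\gamma)=0$.

Now suppose that $\End(E)\neq\ZZ$. The cycle
\[
\gamma+h^2=\tfrac12\sum_{j=1}^3\bigl((h+D_j)^2+(h-D_j)^2\bigr)
\]
is a positive combination of squares of nef divisors (see \eqref{e:nefdivisors}), so $\eps_h(\gamma)\geq-1$. For the reverse inequality, we use the cycles $Z_\lambda$ of Lemma \ref{L:CM}. Since $\gamma$ and $h^2$ annihilate $\cT$, Lemma \ref{L:identities}(3) gives
\[
\eps_h(\gamma)\leq\frac{\gamma\cdot Z_\lambda}{h^2\cdot Z_\lambda}=\frac{24-120\lambda}{24-24\lambda}.
\]
The right-hand side tends to $-1$ as $\lambda\to\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
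For (1), Lemmas \ref{L:nonCM} and \ref{L:extend} provide a nef cycle $\Gamma$ with $\iota^*\Gamma=\gamma$. By the projection formula and Lemma \ref{L:identities}(3),
\[
\Gamma\cdot\zeta=\gamma\cdot(4h^2-\gamma)=96-120=-24 .
\]

For (2), Lemma \ref{L:CM} gives $4Z_{1/4}\equiv4h^2-\gamma$. By (I2), the effective cycle $4\iota_*Z_{1/4}$ is homologous to $\zeta$.

For (3), extend $\iota$ to a closed embedding of smooth projective schemes over some $\ZZ[1/N]$, and let $p\nmid N$. The comparison theorem and smooth proper base change identify the $\ell$-adic cohomology rings of $E_p$, $A_p$ and $W_p$ with the singular cohomology rings of $E$, $A$ and $W$ with coefficients in $\overline{\QQ}_\ell$. These identifications commute with pullbacks, so they respect $\cT$. The subspace $\cT$ is defined over $\QQ$, so condition (I2) does not depend on the coefficient field. It therefore holds for $\iota_p$. By Remark \ref{R:Deuring}, Lemma \ref{L:CM} applies to $E_p$, and we conclude as in (2).

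For (4), take $x=\omega$ and $y=i\overline\omega$ as in the proof of Lemma \ref{L:nonCM}, and represent all classes by translation-invariant forms. Then $h=i\sum\omega_j\wedge\overline\omega_j$. The class $ib$ is the real $(1,1)$-form whose Hermitian matrix in this basis is block diagonal, with two blocks $\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$. Its eigenvalues are $\pm1$, so the forms $\kappa_\pm=h\pm\frac{\sqrt3}{2}\,ib$ are K\"ahler. Hence
\[
\Theta=2\kappa_+^2+2\kappa_-^2=4h^2-3b^2
\]
is a closed strongly positive form on $A$. By Lemma \ref{L:identities}(2), $\Theta\equiv4h^2-\gamma$. The direct image $\iota_*\Theta$ is a closed strongly positive current on $W$, and it is cohomologous to $\zeta$ by (I2).
\end{proof}

\section{Applications to specialization}

We pass to other dimensions by taking products. Let $X_0$ be a smooth projective variety, let $k\geq2$ and $j\geq 0$, and put $X=X_0\times\PP^{k-2}\times\PP^j$. Denote the hyperplane classes of the last two factors by $H_1$ and $H_2$. For a cycle $\Gamma$ of codimension two and a cycle $Z$ of dimension two on $X_0$, set
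\[
\Gamma^+=\mathrm{pr}_1^*\Gamma\cdot H_1^{k-2}\quad\text{and}\quad Z^+=Z\times\PP^{k-2}\times\{\mathrm{pt}\}.
\]
Then $\Gamma^+\cdot Z^+=\Gamma\cdot Z$. If $\Gamma$ is nef, then so is $\Gamma^+$. Indeed, for a $k$-dimensional subvariety $V\subseteq X$, the class $\mathrm{pr}_{1*}(H_1^{k-2}\cdot V)$ is effective.

\begin{corollary}\label{C:nef}
Let $2\leq k\leq n-2$. There are a smooth projective $n$-fold $X$ over $\QQ$, an ample divisor $H$, and a cycle $\eta$ of codimension $k$, such that $\eps_H(\eta)\geq1$ over $\CC$ and $\eps_H(\eta_p)\leq-1$ for all $p\gg0$. On $E^4$, with $E/\QQ$ any curve without complex multiplication, the cycle $\eta=2\gamma+h^2$ gives equality in both inequalities at every prime of good reduction.
\end{corollary}

\begin{proof}
The last assertion is Theorem \ref{T:threshold}, in view of Remark \ref{R:Deuring}. In general, take $X_0=E^4$, $j=n-k-2$, and $H=h+H_1+H_2$. Over $\CC$, the cycle $\gamma^+$ is nef. Since $H^k\cdot Z^+=\binom k2\,h^2\cdot Z$, we have $\eps_H(\gamma_p^+)\leq-1/\binom k2$. So we may take $\eta=k(k-1)\gamma^++H^k$.
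\end{proof}

\begin{corollary}\label{C:psef}
Let $2\leq k\leq n-3$. There are a smooth projective $n$-fold $X$ over $\QQ$ and a $k$-dimensional cycle on $X$ that is not pseudoeffective over $\CC$, but has effective class modulo every $p\gg0$. There is also a two-dimensional cycle with these properties on a projective bundle over a Grassmannian.
\end{corollary}

\begin{proof}
Take $X_0=W_3$ from Example \ref{E:fivefold} and $j=n-k-3$, and let $\Gamma$ and $\zeta$ be as in Theorem \ref{T:main}. Then $\Gamma^+$ is nef, $\Gamma^+\cdot\zeta^+=-24$, and $\zeta_p^+$ has effective class for $p\gg0$. For the last assertion, apply Theorem \ref{T:main} to Example \ref{E:bundle} with $E=E_3$.
\end{proof}

\begin{corollary}\label{C:family}
The fivefolds $W_t$ of Example \ref{E:fivefold} form a smooth projective family over $U$, and the cycles $\zeta_t$ of Theorem \ref{T:main} form a family of cycles. The cycle $\zeta_t$ is pseudoeffective if and only if $E_t$ has complex multiplication. The set of such $t$ is countable and dense in $U(\CC)$.
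\end{corollary}

\begin{proof}
The total space is the blow-up of $Y\times U$ along $\{(z,t):z\in A_t\cap H\}$, which is smooth over $U$. It contains the abelian scheme $\{(z,t):z\in A_t\}$, on which $h$ and the $D_j$ are defined. The second assertion follows from parts (1) and (2) of Theorem \ref{T:main}. The third holds because the quadratic irrationalities are countable and dense in the upper half plane.
\end{proof}

\section{Applications to positive currents}

\subsection{Classes of positive currents}

\begin{corollary}\label{C:currents}
Let $2\leq k\leq n-3$. There are a smooth projective complex $n$-fold $X$, a K\"ahler form $\kappa$ on $X$, and a closed current $T$ of bidimension $(k,k)$ with the following properties: $T-\kappa^{n-k}$ is strongly positive, and $T$ is cohomologous to an algebraic cycle that is not pseudoeffective.
\end{corollary}

\begin{proof}
Take $X$, $\Gamma^+$ and $\zeta^+$ as in the proof of Corollary \ref{C:psef}. By Theorem \ref{T:main}(4), $\zeta^+$ is cohomologous to a closed strongly positive current $T_0$. Let $\kappa$ be a K\"ahler form whose class is a small rational multiple of an ample divisor, and put $T=T_0+\kappa^{n-k}$. Since $\Gamma^+\cdot T_0=-24$, we have $\Gamma^+\cdot T<0$ once the multiple is small enough.
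\end{proof}

\subsection{Currents of bidimension $(1,1)$}

For curves, there can be no obstruction at the level of classes. The analogue of condition (I3) still confines any approximating cycles to a subvariety, and this is enough to obstruct the approximation of a current.

\begin{theorem}\label{T:curves}
Let $B\subseteq\PP^3$ be a smooth complex quartic surface of Picard number less than $20$. Let $W$ be the blow-up of $\PP^3$ along a transversal intersection $C$ of $B$ with a quintic. Then $W$ carries a closed positive current of bidimension $(1,1)$ that is cohomologous to a curve, but is not a weak limit of effective one-cycles with real coefficients.
\end{theorem}

\begin{proof}
Let $H$ be the pullback of a plane and let $G$ be the exceptional divisor. Let $\iota\colon B\to W$ be the inclusion of the strict transform, which has class $4H-G$. The divisor $L_0=5H-G$ is base point free, ample over $\PP^3$, and trivial on $B$. As in Example \ref{E:fivefold}, set $\Lambda=L_0+H$ and $L=2L_0$. Then $\Lambda$ is ample, $\iota^*L=0$, and $L-\Lambda\sim B$.

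Since $h^{1,1}(B)=20$, there is a K\"ahler form $\kappa$ on $B$ whose class does not lie in $\NS(B)_\RR$. Scale it so that $\kappa\cdot H|_B=4$, and set $T=\iota_*\kappa$. The space $H^2(W)$ is spanned by $H$ and $G$, and both restrict to multiples of $H|_B$. Hence $T$ is cohomologous to a plane section of $B$.

Suppose that effective real one-cycles $Z_m$ converge weakly to $T$. Write $Z_m=Z_m'+Z_m''$, where $Z_m'$ is supported on $B$ and no component of $Z_m''$ lies in $B$. Then
\[
0\leq\Lambda\cdot Z_m''\leq L\cdot Z_m''=L\cdot Z_m\longrightarrow L\cdot T=0 .
\]
So the mass of $Z_m''$ tends to zero, and $Z_m'\to T$. Every smooth form on $B$ extends to a smooth form on $W$, and hence $Z_m'\to\kappa$ as currents on $B$. The class of $\kappa$ then lies in the closed subspace $\NS(B)_\RR$ of $H^2(B,\RR)$, which contradicts its choice.
\end{proof}

In bidimension $(1,1)$, positive currents are strongly positive, so Theorem \ref{T:curves} contradicts $(\mathrm{HC}^+)$. The current $T\times\{\mathrm{pt}\}$ on $W\times\PP^{n-3}$ is a counterexample in any dimension $n\geq3$, because approximating cycles could be pushed forward to $W$. Combined with \cite{Dem,BH,AB}, this shows that for $0<k<n$, the statement $(\mathrm{HC}^+)$ holds on all smooth projective $n$-folds exactly when $k=n-1$.

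\end{document}
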